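\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Comment}[section]
\newcommand{\E}{\mathrm{E}}
\renewcommand{\Pr}{\mathrm{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\se}{\widehat{\mathrm{se}}}
\newcommand{\cN}{\mathcal{N}}
\renewcommand{\hat}{\widehat}
\newcommand{\step}[1]{\medskip\noindent #1}

\begin{document}

\title[Inference beyond Square-Root Sparsity]{Inference on Treatment Effects beyond Square-Root Sparsity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study inference on a treatment effect in a partially linear model with $n$ observations and $p$ controls of unknown covariance, of which $s$ matter. The post-double-selection estimator of Belloni, Chernozhukov and Hansen requires $s^2\log^2p=o(n)$. When $p=O(n)$, we give a root-$n$ consistent, asymptotically normal estimator under the weaker condition $s^3\log^3p=o(n^2)$. The errors may be heteroscedastic and non-Gaussian, and the covariance matrix of the sub-Gaussian controls is unrestricted.

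The exponent $2/3$ is optimal. More generally, let $s_-\le s_+$ be the sparsities of the two equations. For all $p\ge(1+\varepsilon)n$, the minimax rate over Gaussian designs with bounded sparse eigenvalues is, up to logarithmic factors,
\[
\frac1{\sqrt n}+\min\Big\{\frac{s_-}{n},\ \frac{\sqrt p}{n}\Big(1+\frac{s_+\sqrt{s_-}}{n}\Big)\Big\}.
\]
The results are statistical: our estimator searches over subsets of controls and does not run in polynomial time.
\end{abstract}

\maketitle

\section{Introduction}

An observational study of a treatment is more credible when it adjusts for many potential confounders. Once there are more controls than observations, the adjustment has to rest on some structure, and the usual choice is sparsity. This paper asks how much sparsity is needed.

We work with the partially linear model
\begin{equation}\label{plm}
y_i=d_i\alpha_0+g(z_i)+\zeta_i,\qquad d_i=m(z_i)+v_i,
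\end{equation}
where $\alpha_0$ is the effect of interest, and $g$ and $m$ are each approximated by $s$ terms from a dictionary of $p$ controls. Theorem 1 of Belloni, Chernozhukov and Hansen \cite{BCH} shows that least squares after double selection is root-$n$ consistent and asymptotically normal if $s^2\log^2(p\vee n)=o(n)$. The condition makes a bias of order $s\log p/n$ negligible. Lower bounds show that an error of this order is unavoidable when $s$ is well below $\sqrt p$ \cite{CG}. They do not apply when $p$ is comparable to $n$ and $s\gg\sqrt n$.

Our first contribution is an estimator whose bias in that region is only $(s\log p/n)^{3/2}$. It has three steps.
\begin{itemize}
\item[1.] On one half of the sample, select controls for the treatment equation and for the outcome equation.
\item[2.] On the other half, use the controls to find a matrix $B$ with unit diagonal whose quadratic form is small on every sparse linear combination of controls.
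\item[3.] Regress the outcome residuals on the treatment residuals, with $B$ times the treatment residuals as the instrument.
\end{itemize}
When $p=O(n)$, this gives uniformly valid confidence intervals of length $n^{-1/2}$ for $s\log p=o(n^{2/3})$. The covariance matrix of the controls is neither known nor estimated.

Our second contribution is a matching lower bound. It gives the minimax rate, up to logarithmic factors, for every $p\ge(1+\varepsilon)n$ and for unequal sparsities in the two equations. In particular, $2/3$ cannot be replaced by a larger exponent.

\textbf{Relationship to literature.} First, we add to the work on sparsity conditions for root-$n$ inference that began with \cite{BCH,ZZ,vdG,JM14}. Sample splitting reduces the requirement to a product condition \cite{DML}. The best results available for unknown designs give a remainder of order $s_-\log p/n$, where $s_-$ is the smaller of the two sparsities \cite{JM18,BZ,BFZ,BCNZ}. Gu \cite{Gu} and Hu and Simchi-Levi \cite{HS} obtain the analogous remainder for general learners and show that it is optimal for a worst-case learner class. With equal sparsities all these results stop at $s\approx\sqrt n$. We improve on them whenever $s_-$ exceeds $\sqrt p$ and $s_+\sqrt p$ is below $n\sqrt{s_-}$, each by logarithmic factors. The exponent $2/3$ also appears in \cite{BZ}, for an unrelated reason and with known covariance.

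Second, we use a second-order bias correction. The matrix $B^*$ in Section 2 is the second-order influence function of Robins et al.\ \cite{Robins}. It involves the inverse covariance matrix, as do the variance estimators with rate $\sqrt p/n$ in \cite{Dicker,VG}. The triple Lasso of Chetverikov, S{\o}rensen and Tsyvinski \cite{CST} estimates this inverse, assuming that the estimate has rows bounded in $\ell_1$. We use $B^*$ only to show that an optimization problem has a good solution. This device is due to Javanmard and Montanari \cite{JM14}, who applied it to linear weights. Optimized quadratic weights have a long history in variance estimation \cite{Rao,JBC}.

Third, we add to the lower bounds for unknown designs. For dense coefficients, \cite{VG,KV} show that an unknown covariance can hide signal, and Lu \cite{Lu} finds the exact rate for a linear functional when $p\asymp n$; it is slower than root-$n$. Our proof also hides signal in the covariance, but it must do so with sparse coefficients. For this we use moment matching, following \cite{CL,CV,WY}.

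\textbf{Paper Organization.} Section 2 defines the estimator, Section 3 gives its limit theory, and Section 4 gives the minimax rate. Section 5 works through two examples. The proofs are in the appendices.

\textbf{Notation.} The data-generating process $\Pr=\Pr_n$ may change with $n$. We write $\|\cdot\|$ for the Euclidean and operator norms, $\|\cdot\|_F$ for the Frobenius norm, and $\|\cdot\|_0$ for the number of nonzero entries. We set $\bar p=p\vee n$, $\Sigma=\E[x_ix_i']$ and $\|\delta\|_\Sigma^2=\delta'\Sigma\delta$. Constants $c,C$ do not depend on $n$ and may change between lines. The relations $a\lesssim b$ and $a\lesssim_Pb$ mean $a=O(b)$ and $a=O_P(b)$, and $\asymp$, $\asymp_P$ are their two-sided versions. ``Wp $\to1$'' means with probability tending to one, and $\TV$ is total variation distance.

\section{Inference on Treatment Effects Conditional on Observables}

\subsection{Framework}
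The observations $(y_i,d_i,z_i)$, $i\le n$, are i.i.d.\ and obey \eqref{plm} with $\E[\zeta_i\mid d_i,z_i]=0$ and $\E[v_i\mid z_i]=0$. The controls $x_i\in\R^p$ are known functions of $z_i$, and
\begin{equation}\label{sparse}
m(z_i)=x_i'\beta_{m0}+r_{mi},\quad g(z_i)=x_i'\beta_{g0}+r_{gi},\qquad \|\beta_{m0}\|_0\le s_m,\quad\|\beta_{g0}\|_0\le s_g .
\end{equation}
The bounds $s_m,s_g\ge1$ are given. Put $s_-=s_m\wedge s_g$ and $s_+=s_m\vee s_g$, and let $k_m,k_g,k_-,k_+$ be the four sparsities multiplied by $\log\bar p$.

\subsection{The Method: Pairwise Weighting after Double Selection}
The first $N=\lceil n/2\rceil$ observations form the main sample, stacked as $Y,D,X$. The others form the auxiliary sample. On the auxiliary sample, let $\hat\beta_m$ minimize $\sum(d_i-x_i'\beta)^2$ over $\|\beta\|_0\le s_m$, and let $(\hat\alpha,\hat\beta_g)$ minimize $\sum(y_i-d_i\alpha-x_i'\beta)^2$ over $\alpha\in\R$ and $\|\beta\|_0\le s_g$. The main-sample residuals are
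\[
\tilde D=D-X\hat\beta_m,\qquad \tilde Y=Y-X(\hat\beta_g+\hat\alpha\hat\beta_m).
\]
For $S\subseteq\{1,\dots,p\}$, let $P_S$ project $\R^N$ onto the span of the columns of $X$ indexed by $S$. On symmetric $N\times N$ matrices define the norm
\[
\cN(B)=\max\Big\{\|B\|,\ \max_{S\ne\emptyset}\sqrt{\frac{n}{|S|\log\bar p}}\,\|P_SBP_S\|\Big\}.
\]
Choose, as a measurable function of $X$,
\begin{equation}\label{program}
\hat B\in\arg\min\big\{\cN(B):\ B=B',\ B_{ii}=1\text{ for all }i,\ \|B\|_F^2\ge p\big\}.
\end{equation}
With $W=(w_i)=\hat B\tilde D$, the estimator and its standard error are
\begin{equation}\label{est}
\check\alpha=\frac{W'\tilde Y}{W'\tilde D},\qquad \se^2=\frac{\sum_{i\le N}w_i^2\hat\zeta_i^2}{(W'\tilde D)^2},\qquad \hat\zeta=\tilde Y-\check\alpha\tilde D .
\end{equation}

The choice $B=I$ gives the usual split-sample estimator. Its bias is the inner product of two estimation errors, and both errors lie in the range of one $P_S$ with $|S|\le4s_+$. The unit diagonal preserves the covariance of the disturbances, which identifies $\alpha_0$. The off-diagonal entries shrink the inner product of the errors by the factor $\|P_SBP_S\|$.

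If $\Sigma$ were known, one could take
\begin{equation}\label{oracle}
B^*_{ii}=1,\qquad B^*_{ij}=-\frac{x_i'\Sigma^{+}x_j}{N-1}\quad(i\ne j),
\end{equation}
where $\Sigma^+$ is the pseudo-inverse. We show that $B^*$ works for all $S$ at once. This property can be checked from $X$ alone, so \eqref{program} finds a matrix that is as good.

The last constraint in \eqref{program} keeps the standard error at the scale on which the bias is controlled. If $p=O(n)$ it can be dropped, because $\|B\|_F^2\ge N$ in any case. The program is then convex, although $\cN$ involves exponentially many subsets.

\section{Theory of Estimation and Inference}

\subsection{Regularity Conditions}
We impose three conditions.

\textbf{Condition AS.} \textit{The model of Section 2.1 holds with $\E[r_{mi}^2+r_{gi}^2]\le a_n^2$, and $e_n:=\sqrt{k_+/n}+a_n\to0$.}

\textbf{Condition SG.} \textit{$\E\exp\{(x_i'\delta)^2/C^2\}\le2$ for every $\delta$ with $\|\delta\|_\Sigma\le1$.}

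\textbf{Condition SM.} \textit{Almost surely, $\E[v_i^2\mid z_i]\ge c$, $\E[\zeta_i^2\mid d_i,z_i]\ge c$, $\E[v_i^4\mid z_i]\le C$ and $\E[\zeta_i^4\mid d_i,z_i]\le C$.}

\begin{remark}
Condition SG holds for every centered Gaussian design, singular or not, and it allows an intercept. We make no assumption on the eigenvalues of $\Sigma$ or on its inverse. On the other hand, \cite{BCH} do not require sub-Gaussian controls, conditional fourth moments, or identically distributed observations.
\end{remark}

\subsection{The Main Result}
The ratio of bias to standard error is governed by
\[
b_n=\frac{k_+\sqrt{k_-}}{n}+a_n\sqrt{k_+}+a_n^2\sqrt n .
\]

\begin{theorem}[Estimation and Inference]\label{thm1}
Assume Conditions AS, SG and SM, and $(\bar p/n)(n^{-1}+e_n^4)\to0$. The last requirement holds automatically if $p=O(n)$. Then
\[
|\check\alpha-\alpha_0|\lesssim_P\frac{\sqrt{\bar p}}{n}\,(1+b_n).
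\]
If moreover $b_n\to0$, then $\se\asymp_P\sqrt{\bar p}/n$ and
\[
(\check\alpha-\alpha_0)/\se\rightsquigarrow N(0,1).
\]
\end{theorem}

\begin{corollary}[Uniformly Valid Confidence Intervals]\label{cor1}
Fix the constants $c,C$ and sequences $p,s_m,s_g,a_n$ that satisfy the growth conditions of Theorem \ref{thm1}, with $b_n\to0$. Let $\mathbf P_n$ be the set of all processes that obey AS, SG and SM with these choices. Then for $\xi\in(0,1)$,
\[
\sup_{\Pr\in\mathbf P_n}\big|\Pr\big(|\check\alpha-\alpha_0|\le\Phi^{-1}(1-\xi/2)\,\se\big)-(1-\xi)\big|\to0 .
\]
\end{corollary}

\begin{remark}
Let $s_m=s_g=s$. The sparsity conditions of \cite{BCH}, namely $a_n\lesssim\sqrt{s/n}$ and $s^2\log^2\bar p=o(n)$, imply $b_n\to0$. Under exact sparsity, $b_n\to0$ means only $s^3\log^3\bar p=o(n^2)$. For $s\gg\sqrt n$ we need approximation errors smaller than $\sqrt{s/n}$; the condition $a_n=o(n^{-1/3})$ is enough. We do not claim semiparametric efficiency. Where the theorem of \cite{BCH} applies, their estimator remains preferable, especially if $p\gg n$.
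\end{remark}

\subsection{Auxiliary Results on Selection and Weights}
Define
\[
\delta_m=\beta_{m0}-\hat\beta_m,\qquad\delta_g=\beta_{g0}-\hat\beta_g-(\hat\alpha-\alpha_0)\hat\beta_m,\qquad e_j=\sqrt{k_j/n}+a_n\quad(j=m,g).
\]

\begin{lemma}[Selection]\label{lem:select}
Under AS, SG and SM, $\|\delta_m\|_\Sigma\lesssim_Pe_m$ and $\|\delta_g\|_\Sigma+|\hat\alpha-\alpha_0|\lesssim_Pe_g$.
\end{lemma}

\begin{lemma}[Weights]\label{lem:weights}
Under SG, $\cN(\hat B)\le C\sqrt{\bar p/n}$ wp $\to1$.
\end{lemma}

Theorem \ref{thm1} holds for any other selector that keeps $O(s_+)$ controls and attains the rates in Lemma \ref{lem:select}.

\section{Optimality: The Minimax Rate}

Let $\mathbf G_n$ be the following class of processes.
\begin{itemize}
\item The controls are $x_i=z_i\sim N(0,\Sigma)$, with $1/2\le\delta'\Sigma\delta\le2$ for all unit vectors $\delta$ such that $\|\delta\|_0\le n/\log^2n$.
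\item The disturbances $v_i,\zeta_i$ are centered normal with variances in $[1/2,2]$, independent of each other and of $x_i$.
\item The representation \eqref{sparse} is exact, and $|\alpha_0|,\|\beta_{m0}\|,\|\beta_{g0}\|\le1$.
\end{itemize}
The first item is a population version of the sparse eigenvalue condition in \cite{BCH}. Define
\begin{align*}
r_n(s_-,s_+)&=\frac1{\sqrt n}+\min\Big\{\frac{s_-}{n},\ \frac{\sqrt p}{n}\Big(1+\frac{s_+\sqrt{s_-}}{n}\Big)\Big\},\\
\underline r_n&=\frac1{\sqrt n}+\frac1n\min\Big\{\frac{s_-}{\log^{12}n},\ \sqrt p\Big\}+\frac1{\log^{30}n}\min\Big\{\frac{s_-}{n},\ \frac{s_+\sqrt{s_-p}}{n^2}\Big\}.
\end{align*}
Then $\underline r_n\ge r_n(s_-,s_+)/\log^{30}n$.

\begin{theorem}[Minimax Rate]\label{thm2}
Fix $\varepsilon\in(0,1]$. Suppose that $p\ge(1+\varepsilon)n$ and $s_+\log^3p\le n$.

(i) There is an estimator $\tilde\alpha$ with $|\tilde\alpha-\alpha_0|\lesssim_Pr_n(k_-,k_+)$ along every sequence $\Pr_n\in\mathbf G_n$.

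(ii) There is $c>0$, depending only on $\varepsilon$, such that for all large $n$,
\[
\inf_{\tilde\alpha}\ \sup_{\Pr\in\mathbf G_n}\Pr\big(|\tilde\alpha-\alpha_0|\ge c\,\underline r_n\big)\ge1/4 .
\]

(iii) Suppose also that $p=O(n)$. For every $\eta>0$ there is $M$ such that (ii) holds, with $n^{-\eta}r_n(s_-,s_+)$ in place of $c\,\underline r_n$, over the subclass in which all eigenvalues of $\Sigma$ lie in $[1/M,M]$.
\end{theorem}

Parts (i) and (ii) agree up to a power of $\log p$. They agree up to a constant when $s_-\ge\sqrt p\log^{12}n$ and $k_+^2k_-\le n^2$. In that range the standard error in Theorem \ref{thm1} has the optimal order. The next statement is read directly from the two bounds.

\begin{corollary}[When the Root-$n$ Rate Is Attainable]
Let $s_-\asymp n^u$ and $s_+\asymp n^w$ with $0<u\le w<1$, and let $\log p\lesssim\log n$.
\begin{itemize}
\item[(i)] If $(1+\varepsilon)n\le p=O(n)$, the rate $n^{-1/2}$ is attainable over $\mathbf G_n$ when $u<1/2$ or $u+2w<2$. It is unattainable when $u>1/2$ and $u+2w>2$.
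\item[(ii)] If $p/n\to\infty$, it is attainable when $u<1/2$ and unattainable when $u>1/2$.
\end{itemize}
\end{corollary}

\begin{remark}
The designs behind the last term of $\underline r_n$ have sparse eigenvalues close to one, but their full condition number grows. Part (iii) shows that, for $p=O(n)$, the exponents are approached by well-conditioned designs. Some polynomial loss is unavoidable there: for a fixed condition number, the estimator of \cite{Lu} has a polynomial rate without any sparsity.
\end{remark}

\section{Theoretical Examples}

In both examples $s_m=s_g=s$, and we omit logarithmic factors.

\textbf{Example 1.} (Proportional Design.) Let $p=2n$ and $s=n^u$. Earlier results for unknown designs give the rate $n^{-1/2}+n^{-(1-u)}$. The minimax rate is $n^{-1/2}+n^{-3(1-u)/2}$. At $u=0.6$, for instance, the earlier bound is $n^{-0.4}$, while \eqref{est} gives valid intervals of length $n^{-1/2}$.

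\textbf{Example 2.} (Larger Dictionaries.) For $2n\le p\le n^{4/3}$, the minimax rate passes through five regimes:
\[
\begin{array}{c|ccccc}
s & [1,\sqrt n] & [\sqrt n,\sqrt p] & [\sqrt p,n^{2/3}] & [n^{2/3},n^2/p] & [n^2/p,n]\\ \hline
\text{rate} & n^{-1/2} & s/n & \sqrt p/n & s^{3/2}\sqrt p/n^2 & s/n
\end{array}
\]
For $p\ge n^{4/3}$, the familiar rate $n^{-1/2}+s/n$ is optimal for all $s$, including $s>\sqrt p$.

\section{Conclusion}

When the number of controls is comparable to the sample size, the boundary for root-$n$ inference is $s\approx n^{2/3}$, and reaching it needs no knowledge of the design. Theorem \ref{thm2} gives the rate on both sides of this boundary and for larger dictionaries. We leave open the exact logarithmic factors, the window $p/n\to1$, and the exact rate for a fixed condition number. We also do not know whether the gain can be obtained in polynomial time.

\appendix

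\section{Proof of Theorem \ref{thm1} and Corollary \ref{cor1}}

Write $B=\hat B$. Let $V,\zeta,R_m,R_g$ stack $v_i,\zeta_i,r_{mi},r_{gi}$ over the main sample, and put $\Delta_j=X\delta_j+R_j$ for $j=m,g$. Then
\[
\tilde D=V+\Delta_m,\qquad\tilde Y=\alpha_0\tilde D+\zeta+\Delta_g .
\]
Let $\mathcal Z$ be generated by the auxiliary sample and $z_1,\dots,z_N$. The quantities $B,\Delta_m,\Delta_g$ are $\mathcal Z$-measurable. Lemmas \ref{lem:select} and \ref{lem:weights} and Markov's inequality give
\begin{equation}\label{facts}
\begin{gathered}
\|B\|\lesssim_P\sqrt{\bar p/n},\qquad \bar p/2\le\|B\|_F^2\le N\|B\|^2\lesssim_P\bar p,\\
\|X\delta_j\|\lesssim_P\sqrt n\,e_j,\qquad\|R_j\|\lesssim_P\sqrt n\,a_n,\qquad\|B\Delta_j\|\lesssim_P\sqrt{\bar p}\,e_n .
\end{gathered}
\end{equation}

\step{Step 1. (Main)} We have $\check\alpha-\alpha_0=(W'\zeta+W'\Delta_g)/W'\tilde D$. Steps 2--4 show that
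\[
|W'\Delta_g|\lesssim_P\sqrt{\bar p}\,(e_n+b_n),\quad W'\tilde D/N=\E v_i^2+o_P(1),\quad\|W\|^2\asymp_P\bar p,\quad\|W\|_\infty=o_P(\sqrt{\bar p}).
\]
Given $\mathcal Z$ and $D$, the sum $W'\zeta$ has independent centered terms. Its variance is $\omega^2=\sum w_i^2\E[\zeta_i^2\mid d_i,z_i]\asymp\|W\|^2$. This proves the rate.

The fourth-moment Lyapunov ratio is at most $C\|W\|_\infty^2/\|W\|^2=o_P(1)$, so $W'\zeta/\omega\rightsquigarrow N(0,1)$. If $b_n\to0$, then $W'\Delta_g=o_P(\omega)$, and Step 5 gives $\sum w_i^2\hat\zeta_i^2/\omega^2\to_P1$. The remaining claims follow.

\step{Step 2. (Bias.)} Write $W'\Delta_g=V'B\Delta_g+\Delta_m'B\Delta_g$. Given $\mathcal Z$, the first term is centered with variance at most $C\|B\Delta_g\|^2$. So it is $O_P(\sqrt{\bar p}\,e_n)$.

Both $\delta_m$ and $\delta_g$ are supported in one set $S$ with $|S|\le4s_+$. Hence
\begin{align*}
|\Delta_m'B\Delta_g|&\le\|P_SBP_S\|\,\|X\delta_m\|\,\|X\delta_g\|+\|B\|\big(\|R_m\|\,\|\Delta_g\|+\|X\delta_m\|\,\|R_g\|\big)\\
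&\lesssim_P\sqrt{\bar p/n}\,\big(\sqrt{k_+/n}\;ne_me_g+na_ne_n\big)\lesssim\sqrt{\bar p}\;b_n .
\end{align*}

\step{Step 3. (Denominator.)} Since $B_{ii}=1$, the difference $V'BV-\|V\|^2$ is conditionally centered, with variance at most $C\|B\|_F^2$. Also $|V'B\Delta_m|\lesssim_P\sqrt{\bar p}\,e_n$ and $|\Delta_m'B\Delta_m|\lesssim_P\sqrt{\bar pn}\,e_n^2$. All three terms are $o_P(n)$ by the growth condition.

\step{Step 4. (Instrument.)} We have $\|W-BV\|=o_P(\sqrt{\bar p})$. Given $\mathcal Z$, the mean of $\|BV\|^2$ is of exact order $\|B\|_F^2$, and its variance is at most $C\|B^2\|_F^2\le CN\|B\|^4\lesssim_P\bar p^2/n$. So $\|W\|^2\asymp_P\bar p$. Finally, $\E[\sum_i(BV)_i^4\mid\mathcal Z]\le CN\|B\|^4$ gives $\|BV\|_\infty\lesssim_Pn^{-1/4}\sqrt{\bar p}$.

\step{Step 5. (Variance Estimation.)} Given $\mathcal Z$ and $D$, the sum $\sum w_i^2\zeta_i^2$ has mean $\omega^2$ and variance at most $C\sum w_i^4=o_P(\bar p^2)$. It remains to show that $\sum w_i^2(\hat\zeta_i-\zeta_i)^2=o_P(\bar p)$. Here
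\[
\hat\zeta_i-\zeta_i=\Delta_{gi}-(\check\alpha-\alpha_0)(v_i+\Delta_{mi}),\qquad\check\alpha-\alpha_0=o_P(1).
\]
The sum $\sum w_i^2v_i^2$ has $\mathcal Z$-conditional mean at most $C(\|B\|_F^2+\|B\Delta_m\|^2)\lesssim_P\bar p$. For $j=m,g$,
\[
\sum_iw_i^2\Delta_{ji}^2\le2\sum_i(BV)_i^2\Delta_{ji}^2+2\|B\Delta_m\|^2\|\Delta_j\|_\infty^2 .
\]
The first term has conditional mean at most $C\|B\|^2\|\Delta_j\|^2\lesssim_P\bar pe_n^2$. For the second, $\delta_j$ is independent of $X$, so SG gives $\|\Delta_j\|_\infty\lesssim_Pe_n\sqrt{\log n}+\sqrt n\,a_n$. Therefore $e_n\|\Delta_j\|_\infty\lesssim_Pb_n$, and the second term is $O_P(\bar pb_n^2)$. This proves the theorem.

For Corollary \ref{cor1}, apply the theorem to a sequence $\Pr_n\in\mathbf P_n$ that comes within $1/n$ of the supremum. \qed

\section{Proofs of Lemmas \ref{lem:select} and \ref{lem:weights}}

Let $\mathcal T_j$ be the union, over $|S|=j$, of the spans of $\beta_{m0}$ and the coordinate vectors indexed by $S$. Take a $1/4$-net of the $\|\cdot\|_\Sigma$-unit sphere in each span. For large $n$ these nets contain at most $p^j9^{j+1}\le\bar p^{2j}$ points in all. The supremum of a linear or quadratic form is at most twice its maximum over the nets. So a pointwise bound that fails with probability $Ce^{-t}$, used with $t=3j\log\bar p$, holds uniformly over $\mathcal T_j$ and over $j$, wp $\to1$.

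In particular, Bernstein's inequality gives $c_0\in(0,1/3)$ such that, wp $\to1$,
\begin{equation}\label{iso}
\tfrac12\|\delta\|_\Sigma^2\le\|X\delta\|^2/N\le2\|\delta\|_\Sigma^2\qquad\text{for all }\delta\in\mathcal T_j,\quad j\log\bar p\le c_0n .
\end{equation}

\subsection{Proof of Lemma \ref{lem:select}}
In this proof all arrays refer to the auxiliary sample, for which \eqref{iso} also holds. We first show that for $U\in\{V,\zeta\}$ and $k=j\log\bar p\le c_0n$,
\begin{equation}\label{mult}
\sup\{|U'X\delta|:\ \delta\in\mathcal T_j,\ \|\delta\|_\Sigma\le1\}\lesssim_P\sqrt{nk}.
\end{equation}
Let $U_i^\circ$ be $U_i1\{|U_i|\le\sqrt{n/k}\}$ minus its conditional mean given $z_i$. By SM, $\E\|U-U^\circ\|^2\le Ck$. So by \eqref{iso}, $U-U^\circ$ contributes $O_P(\sqrt{nk})$. By SM and SG, $\E|U_i^\circ x_i'\delta|^l\le C^l\,l!\,(n/k)^{(l-2)/2}$ for $l\ge2$. Bernstein's inequality bounds $|U^{\circ\prime}X\delta|$ by $C(\sqrt{nt}+t\sqrt{n/k})$ with probability $1-2e^{-t}$. Taking $t=3k$ proves \eqref{mult}.

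Now put $\Delta_\alpha=\hat\alpha-\alpha_0$, $\delta=\Delta_\alpha\beta_{m0}+\hat\beta_g-\beta_{g0}\in\mathcal T_{2s_g}$, and $\varrho^2=\|\delta\|_\Sigma^2+\Delta_\alpha^2$. The fitted values differ from $D\alpha_0+X\beta_{g0}$ by $F=X\delta+\Delta_\alpha(V+R_m)$. By \eqref{iso}, \eqref{mult}, $\|V\|^2\asymp_Pn$ and $\|R_m\|=o_P(\sqrt n)$, we have $\|F\|^2\asymp_Pn\varrho^2$. The definition of least squares gives
\[
\|F\|^2\le2F'\zeta+2F'R_g\lesssim_P\varrho\,(\sqrt{nk_g}+na_n).
\]
So $\varrho\lesssim_Pe_g$. The same argument without the regressor $d_i$ gives $\|\delta_m\|_\Sigma\lesssim_Pe_m$. Finally, $\delta_g=-\delta+\Delta_\alpha\delta_m$. \qed

\subsection{Proof of Lemma \ref{lem:weights}}
Let $\xi_i=(\Sigma^+)^{1/2}x_i$, and stack these as the rows of $\Xi$. They are isotropic and sub-Gaussian in the range of $\Sigma$, which has dimension at most $p$. By Bernstein's inequality and a net, $\|\Xi\|\le C\sqrt{\bar p}$ with probability at least $1-e^{-3n}$. For a fixed unit vector $u$, $\|\Xi u\|\le C\sqrt n$ with the same probability. A tilde denotes an independent copy, and we use the decoupling inequality (T1) of Appendix E.

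\step{Step 1. (Operator norm of $B^*$.)} Fix a unit vector $u\in\R^N$. The decoupled version of $\sum_{i\ne j}u_iu_j\xi_i'\xi_j$ is $\sum_iu_i\xi_i'f_i$, where $f_i=\sum_{j\ne i}u_j\tilde\xi_j$ and $\|f_i\|\le\|\tilde\Xi\|$. Given $\tilde\Xi$, this sum has mean at most $\sqrt N\|\tilde\Xi\|$ in absolute value and is sub-Gaussian with scale $C\|\tilde\Xi\|$. So it is at most $C\sqrt{n\bar p}$ in absolute value with probability $1-Ce^{-3n}$. A net of $9^N$ points gives $\|B^*\|\le C\sqrt{\bar p/n}$ wp $\to1$.

\step{Step 2. (Sparse directions.)} Fix $\delta$ with $\|\delta\|_\Sigma=1$, and put $u=\Sigma^{1/2}\delta$ and $\eta_i=\xi_i\xi_i'u-u$. The $\eta_i$ are centered, and $\eta_i'f$ is sub-exponential with scale $C\|f\|$ for each fixed $f$. Expanding \eqref{oracle},
\[
\frac{\delta'X'B^*X\delta}{N}=-\frac1N\sum_i\eta_i'u-\frac1{N(N-1)}\sum_{i\ne j}\eta_i'\eta_j .
\]
Let $1\le t\le n$. The first term is at most $C\sqrt{t/n}$ in absolute value with probability $1-2e^{-t}$. The decoupled version of the double sum is $\sum_i\eta_i'f_i$, now with $f_i=\sum_{j\ne i}\tilde\eta_j$. With probability $1-2e^{-3n}$,
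\[
\max_i\|f_i\|\le\|\tilde\Xi\|\,\|\tilde\Xi u\|+N\le C\sqrt{n\bar p}.
\]
Bernstein's inequality, given $\tilde\Xi$, bounds the sum by $C\sqrt{n\bar p}\sqrt{nt}$. Thus
\[
|\delta'X'B^*X\delta|/N\le C\sqrt{\bar p/n}\,\sqrt{t/n}\qquad\text{with probability }1-Ce^{-t}.
\]
By the net argument and \eqref{iso}, wp $\to1$,
\[
\|P_SB^*P_S\|\le C\sqrt{\bar p/n}\,\sqrt{|S|\log\bar p/n}\qquad\text{whenever }|S|\log\bar p\le c_0n .
\]
For larger $S$ this follows from Step 1. Hence $\cN(B^*)\le C\sqrt{\bar p/n}$.

\step{Step 3. (Feasibility.)} Fix $X$. Let $E$ be symmetric with zero diagonal and independent entries $\pm2\sqrt p/N$ above it, so that $\|E\|_F^2\ge p$. By Hoeffding's inequality, $|u'Eu|\le C\sqrt{pt}/n$ with probability $1-2e^{-t}$ for each unit $u$. Nets in $\R^N$ and in the ranges of the $P_S$ show that some realization has $\cN(E)\le C\sqrt{p/n}$. One of $B^*+E$ and $B^*-E$ has Frobenius norm at least $\|E\|_F$, so it is feasible in \eqref{program}. \qed

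\section{Proof of Theorem \ref{thm2}(i)}

Processes in $\mathbf G_n$ obey AS, SG and SM with $a_n=0$. Suppose that the minimum in $r_n(k_-,k_+)$ is attained by its second term. Then $\sqrt p\le k_-$ and $pk_+^2\le n^2k_-$, so
\[
(p/n)(n^{-1}+e_n^4)\le k_-^2/n^2+k_-/n\to0,
\]
and Theorem \ref{thm1} applies. Otherwise we need the rate $n^{-1/2}+k_-/n$. For completeness we derive it by the known constructions of \cite{JM14,BCNZ,Gu}.

\step{Step 1. (The case $s_g\le s_m$.)} Choose $W$ to minimize
\[
\|W\|/\sqrt n+\max_{|S|\le2s_g}\|P_SW\|/\sqrt{k_g}\qquad\text{subject to }W'D=N .
\]
The feasible point $NV/V'D$ has value $O_P(1)$, by Gaussian tail bounds and a union bound. Lemma \ref{lem:select} and $\|\beta_{m0}\|_\Sigma\le\sqrt2$ give $\|X(\hat\beta_g-\beta_{g0})\|\lesssim_P\sqrt{k_g}$. Since $W$ depends only on $(X,D)$,
\[
W'(Y-X\hat\beta_g)/N-\alpha_0=W'\zeta/N+W'X(\beta_{g0}-\hat\beta_g)/N=O_P(n^{-1/2}+k_g/n).
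\]

\step{Step 2. (The case $s_m<s_g$.)} Let $\hat M$ be the auxiliary-sample mean of $x_iy_i$, and let $|f|_*=\max_{|S|\le2s_m}\|f_S\|$. Choose $Z\in\R^N$ to minimize
\[
\|Z\|/\sqrt n+\sqrt{n/k_m}\;|X'Z/N-\hat M|_* .
\]
By Bernstein's inequality and nets, $\hat M$, $X'Y/N$ and $X'\E[Y\mid X]/N$ are all within $O_P(\sqrt{k_m/n})$ of $\E[x_iy_i]$ in $|\cdot|_*$. So $Z=\E[Y\mid X]$ has value $O_P(1)$. The minimizer therefore satisfies $\|Z\|\lesssim_P\sqrt n$ and $|X'(Y-Z)/N|_*\lesssim_P\sqrt{k_m/n}$, and it is independent of $V$. Hence
\[
(Y-Z)'\tilde D/N=Y'V/N-Z'V/N+(Y-Z)'X\delta_m/N=\alpha_0\E v_i^2+O_P(n^{-1/2}+k_m/n).
\]
Also $\|\tilde D\|^2/N=\E v_i^2+O_P(n^{-1/2}+k_m/n)$. The ratio has the required rate. \qed

\section{Proof of Theorem \ref{thm2}(ii) and (iii)}

We use Le Cam's method. Suppose that two priors, indexed by $\sigma=\pm1$, set $\alpha_0=-\sigma\theta$ and give $\mathbf G_n$ probability $1-o(1)$. Suppose also that the two laws of the data are within $1/3+o(1)$ in total variation. Then every estimator errs by at least $\theta$, with probability at least $1/3-o(1)$, at some point of $\mathbf G_n$.

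It suffices to do this for each term of $\underline r_n$. The term $n^{-1/2}$ follows from Pinsker's inequality with $\Sigma=I$ and $\beta_{m0}=\beta_{g0}=0$. This term dominates if $s_-<\sqrt n$, so assume $s_-\ge\sqrt n$. Steps 1--5 treat the third term and Step 6 the second. Constants may depend on $\varepsilon$. In this appendix $X$ has all $n$ rows.

The idea is as follows. Correlated coefficients on a block $X_1$ of $p_1$ controls create a cross-covariance between the outcome and the treatment that is proportional to $X_1X_1'/p_1=I+H$. The part $I$ looks exactly like a change in $\alpha_0$. We cancel the part $H$ using coefficients on a second block, which depend on hidden features of $\Sigma$.

\step{Step 1. (Parameters.)} Let $K=\lceil K_0\log n\rceil$, with a constant $K_0$ fixed below, and set
\begin{gather*}
\lambda_0=\min\{1,\,s_+/\sqrt{ns_-}\},\qquad p_2=\lceil(1+\varepsilon/2)n\rceil,\qquad p_1=\min\{p-p_2,\,\lfloor n/\lambda_0^2\rfloor\},\\
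L=\lfloor n/K^2\rfloor,\qquad\tau=K^{-1}\sqrt{p_1/n},\qquad\mu=1/(K\sqrt n).
\end{gather*}
Then $\varepsilon n/4\le p_1\le n^2$. We use two blocks of controls $X=(X_1,X_2)$, of widths $p_1$ and $p_2$. Any other controls are independent standard normal with zero coefficients, and we ignore them. Put
\[
H=X_1X_1'/p_1-I,\qquad Q=p_2(X_2X_2')^{-1},
\]
and let $\mathcal X$ be the set of $X$ such that
\[
c_1nI\preceq X_2X_2'\preceq C_1nI,\qquad\|H\|\le C_1\sqrt{n/p_1},\qquad\text{all columns have norm at most }2\sqrt n .
\]
The constants $c_1,C_1$ come from Step 2. They depend only on $\varepsilon$, and not on $K_0$ or on the numbers $t_\kappa\ge0$ chosen next. On $\mathcal X$ we have $\|\tau H\|\le C_1/K$. So for large $n$, the spectra of $Q$ and $Q-\tau H$ lie in a fixed interval $[z_-,z_+]\subset(0,\infty)$.

Apply Lemma \ref{lem:rational} to this interval with $w_0=0$. It gives $t_\kappa$, $\gamma_\kappa$, a function $F$, and a bound $\Gamma=CK^5$. Fix $K_0$ so large that $2^{-K}\le n^{-3}$ and $(1-z_-/z_+)^K\le n^{-3}$. Then on $\mathcal X$,
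\begin{equation}\label{cancel}
F(Q)-F(Q-\tau H)=-\tau H+\mathcal E,\qquad\|\mathcal E\|\le1/n .
\end{equation}
Finally, set
\[
\lambda=\frac{\lambda_0}{K^{12}\Gamma},\qquad\theta=\frac{s_-\lambda\tau}{20nK^{12}} .
\]
Then $\lambda\tau\le1$, and $\theta\asymp K^{-30}\min\{s_-/n,\ s_+\sqrt{s_-p}/n^2\}$, as required.

\step{Step 2. (The prior on the design.)} Introduce $p_2\times L$ matrices $O_{\kappa l}$, for $\kappa\le K$ and $l\in\{0,1\}$. Let $O$ collect all of them side by side, and let $O_*$ collect those with $l=1$. Let $G$ be $p_1\times KL$, and define
\[
\mathcal G=\big\{\|O\|\le2,\ \|G'G-I\|\le1/(8\tau+1)\big\}.
\]
Give $(X,G,O)$ the joint density proportional to
\begin{multline}\label{gibbs}
1_{\mathcal G}\exp\Big\{\sqrt\tau\,\tr(G'X_1'X_2O_*)-\tfrac12\Big(\|X\|_F^2+\sum_{\kappa,l}t_\kappa\|X_2O_{\kappa l}\|_F^2\\
+\tau\|X_2O_*\|_F^2+p_1\|G\|_F^2+p_2\|O\|_F^2\Big)\Big\}.
\end{multline}

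(a) \textit{The law of $X$ given $(G,O)$.} Put
\[
R=\sqrt\tau\,GO_*',\qquad\Omega=I+\sum_{\kappa,l}t_\kappa O_{\kappa l}O_{\kappa l}'+\tau O_*(I-G'G)O_*' .
\]
On $\mathcal G$ we have $\Omega\succeq I/2$ and $\|R\|^2\le8\tau$. Each row $(x_1,x_2)$ of $X$ enters the exponent of \eqref{gibbs} through $-\frac12(\|x_1-Rx_2\|^2+x_2'\Omega x_2)$. So the density is integrable. Given $(G,O)$, the rows are i.i.d.\ centered normal with
\begin{equation}\label{rows}
x_2\sim N(0,\Omega^{-1}),\qquad x_1=Rx_2+\xi,\qquad\xi\sim N(0,I)\text{ independent of }x_2 .
\end{equation}
The marginal law of $(G,O)$ thus defines a prior on $\Sigma$, the same for both values of $\sigma$. It is invariant under separate left rotations of $G$ and of $O$.

(b) \textit{Sparse eigenvalues.} Let $P_G$ and $P_O$ project onto the column spans of $G$ and $O$. These spans are rotation invariant in law and have dimension at most $2KL=o(n)$. By (T4), wp $\to1$, all unit vectors $\delta=(\delta_1,\delta_2)$ with $\|\delta\|_0\le n/\log^2n$ satisfy
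\[
\|P_O\delta_2\|^2=o(1),\qquad\|R'\delta_1\|^2\le8\tau\|P_G\delta_1\|^2=o(\tau n/p_1)=o(1).
\]
The matrix $\Omega$ is the identity on the orthogonal complement of the span of $O$, and $R'\delta_1$ lies in that span. So \eqref{rows} gives, uniformly in such $\delta$,
\[
\delta'\Sigma\delta=\|\delta_1\|^2+(\delta_2+R'\delta_1)'\Omega^{-1}(\delta_2+R'\delta_1)=1+o(1).
\]

(c) \textit{$X\in\mathcal X$ wp $\to1$.} The bound on the columns follows from (b) and chi-squared tails. We have $I-P_O\preceq\Omega^{-1}\preceq2I$, and $I-P_O$ has rank at least $(1+\varepsilon/4)n$. So (T2) gives the bounds on $X_2X_2'$. Write $X_1=X_2R'+\Xi$, where $\Xi$ is standard normal. The matrix $X_2R'$ has rank at most $n$ and norm at most $C\sqrt{n\tau}$. By (T2) again,
\[
\|H\|\le\|\Xi\Xi'/p_1-I\|+Cn(\sqrt\tau+\tau)/p_1\le C_1\sqrt{n/p_1}.
\]

(d) \textit{The law of $O$ given $X\in\mathcal X$.} First drop $1_{\mathcal G}$ from \eqref{gibbs}. Given $X$ and $O$, we then have $G=\bar G+Z/\sqrt{p_1}$, where $\bar G=\sqrt\tau X_1'X_2O_*/p_1$ and $Z$ is standard normal. Integrating out $G$ shows that the columns of $O$ are independent. Those of $O_{\kappa l}$ have law $N(0,C_{\kappa l})$, with
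\begin{equation}\label{post}
C_{\kappa l}=\big(p_2I+X_2'(t_\kappa I-l\tau H)X_2\big)^{-1},\qquad X_2C_{\kappa l}X_2'=(Q-l\tau H+t_\kappa I)^{-1}.
\end{equation}
Since $\|\tau H\|\le C_1/K$, we have $0\prec C_{\kappa l}\preceq2I/p_2$.

Under this Gaussian law, (T2) gives $\|O\|\le2$ wp $\to1$. Then $\|\bar G\|^2\le C\tau n/p_1\le C$. As $\bar G$ has rank at most $KL\le n/K$, (T2) also gives
\[
\|G'G-I\|\le C\big(\sqrt{KL/p_1}+\tau n/p_1\big)\le CK^{-1/2}\sqrt{n/p_1}=o\big(1/(8\tau+1)\big).
\]
So $\mathcal G$ has probability $1-o(1)$, uniformly over $X\in\mathcal X$. The true conditional law is this Gaussian law conditioned on $\mathcal G$. The two are therefore within $o(1)$ in total variation.

\step{Step 3. (The prior on the coefficients.)} We use the sparse laws $\pi_\rho$ and $\pi_\rho[u,\Lambda]$ of Lemma \ref{lem:match}. For $f\in\R^{p_2}$, let $\mathsf S_\rho(f)$ have independent entries, defined as follows.
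\begin{itemize}
\item If $|f_j|\le\rho K^{-9}$, entry $j$ is the first coordinate of a draw from $\pi_\rho[(f_j,0),0]$.
\item Otherwise, it is $f_j$ plus the first coordinate of a draw from $\pi_\rho$.
\end{itemize}
Set
\begin{gather*}
\rho_1=\frac{s_-}{20p_1},\quad\rho_\pm=\frac{s_\pm}{20p_2},\quad\nu_1=\frac{\lambda\tau\rho_1}{K^{10}},\quad\nu_2=\frac{\rho_-}{K^{10}},\quad\Lambda_\sigma=\begin{pmatrix}1&\sigma\\ \sigma&1\end{pmatrix},\\
J=\frac{\lambda p_2}{L}\sum_\kappa\gamma_\kappa\big(O_{\kappa0}O_{\kappa0}'-O_{\kappa1}O_{\kappa1}'\big).
\end{gather*}
These choices give
\begin{equation}\label{balance}
\theta=\mu^2\nu_1p_1=\mu^2\nu_2p_2\lambda\tau .
\end{equation}
Independently of $(X,G,O)$, draw independent pairs
\[
(\psi_{1j},\varphi_{1j})\sim\pi_{\rho_1}[0,\nu_1\Lambda_\sigma]\quad(j\le p_1),\qquad(h_j,\varphi_{2j})\sim\pi_{\rho_-}[0,\nu_2\Lambda_\sigma]\quad(j\le p_2).
\]
Then draw $\psi_2=\mathsf S_{\rho_+}(Jh)$. With $\varphi=(\varphi_1,\varphi_2)$ and $\psi=(\psi_1,\psi_2)$, define
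\[
Y_-=\mu X\varphi+U_-,\qquad Y_+=\mu X\psi+U_+ .
\]
The rows of $(U_-,U_+)$ are i.i.d.\ centered normal, with unit variances and correlation $\alpha_0=-\sigma\theta$.

If $s_m\le s_g$, take $D=Y_-$ and $Y=Y_+$. Then \eqref{plm} holds with $\beta_{m0}=\mu\varphi$ and $\beta_{g0}=\mu(\psi-\alpha_0\varphi)$.

If $s_m>s_g$, draw $\phi=\mathsf S_{\rho_-}(-\alpha_0\psi_2)$, and take $D=Y_+$ and $Y=Y_-+\mu X_2(\alpha_0\psi_2+\phi)$. Then \eqref{plm} holds with $\beta_{m0}=\mu\psi$ and $\beta_{g0}=\mu(\varphi_1-\alpha_0\psi_1,\ \varphi_2+\phi)$.

In both cases $v_i$ and $\zeta_i$ are independent, with variances $1$ and $1-\theta^2$.

\step{Step 4. (The priors concentrate on $\mathbf G_n$.)} Wp $\to1$, at most $s_-/10$ pairs are nonzero in each block. In particular $\|h\|^2\le s_-$. On $\mathcal G$ we have $\|J\|\le4\lambda p_2\Gamma/L\le C\lambda_0K^{-10}$.

The law of $J$ is invariant under orthogonal conjugation, and $J$ is independent of $h$. So, given $h$, the component of $Jh$ orthogonal to $h$ has a uniformly distributed direction. Hence wp $\to1$,
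\[
\max_{j:\,h_j=0}|(Jh)_j|\le C\|J\|\,\|h\|\sqrt{\frac{\log n}{n}}\le CK^{-19/2}\,\frac{s_+}{n}\le\rho_+K^{-9}.
\]
Off the support of $h$, the entries of $\psi_2$ are therefore bounded by one and are nonzero with probability at most $\rho_+$. For these entries, $|\alpha_0\psi_{2j}|\le\theta\le\rho_-K^{-9}$, so the entries of $\phi$ are nonzero with probability at most $\rho_-$.

It follows that wp $\to1$, off the support of $h$, the vectors $\psi_2$ and $\phi$ have at most $s_+/10$ and $s_-/10$ nonzero entries. Thus $\|\beta_{m0}\|_0\le s_m$ and $\|\beta_{g0}\|_0\le s_g$ in both cases. Both vectors have norm at most $C\mu\sqrt{s_+}=o(1)$. Step 2(b) gives the condition on $\Sigma$.

\step{Step 5. (The two laws of the data are close.)} The law of $X$ does not depend on $\sigma$. By Step 2(c) and (d), we may fix $X\in\mathcal X$ and treat $O$ as Gaussian, with covariances \eqref{post}. We now modify the law of the responses three times, each time by $o(1)$ in total variation.

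The noise $(U_-,U_+)$ has covariance at least $I/2$, and the columns of $\mu X$ have norm at most $2/K$. So Lemma \ref{lem:match}(ii) allows us to replace one draw from $\pi_\rho[u,\Lambda]$ by a draw from $\pi_\rho*N(u,\Lambda)$, conditionally on the other variables, at cost $2^{-K}\le n^{-3}$. We make $O(n^2)$ such replacements. We call the resulting draws from $\pi_\rho$ \emph{base variables}. Their law does not depend on $\sigma$.

(a) \textit{Removing the operations $\mathsf S$.} If $s_m>s_g$, replace $\phi$ by $-\alpha_0\psi_2$ plus base variables. Then $Y$ equals $Y_-$ plus independent noise whose law does not depend on $\sigma$. So in both cases it suffices to compare the laws of $(Y_-,Y_+)$. Next replace $\psi_2$ by $Jh$ plus base variables. Now $O$ enters only through the term $\mu X_2Jh$ in $Y_+$.

(b) \textit{Integrating out $O$.} Index the groups by $a=(\kappa,l)$. Write $\mu J=\sum_a\omega_aO_aO_a'$, where $\sum_a|\omega_a|\le C\mu K^{-10}=o(n^{-1/2})$. Put $q_a=h'C_ah$. Conditioning the columns of $O_a$ on their inner products with $h$ shows that, given $h$,
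\[
O_aO_a'h\overset{d}{=}\chi_aC_ah+\sqrt{\chi_a}\;N\big(0,\ q_aC_a-C_ahh'C_a\big),\qquad\chi_a\sim\chi^2_L,
\]
with all these variables independent. So, given $h$ and $(\chi_a)$, the vector $\mu X_2Jh$ is normal. We compare it with $N(\mu X_2\bar Jh,\Psi)$, where
\[
\bar J=\lambda p_2\sum_\kappa\gamma_\kappa(C_{\kappa0}-C_{\kappa1}),\qquad\Psi=L\sum_a\omega_a^2\,\bar q_a\,X_2C_aX_2',\qquad\bar q_a=\E[h_1^2]\,\tr\,C_a .
\]
The matrix $\Psi$ depends on neither $h$ nor $\sigma$, because $\E h_1^2=\rho_-/3+\nu_2$.

The $h_j$ are i.i.d., centered and bounded by one. Therefore
\[
q_a,\bar q_a\le2,\qquad\mathrm{Var}(q_a)\le C\|C_a\|_F^2\le C/n,\qquad\|X_2C_ah\|\le C,\qquad\|X_2C_aX_2'\|_F\le C\sqrt n .
\]
In expectation, the two means differ by at most $C\sum_a|\omega_a|\sqrt L=o(1)$. In expectation and in Frobenius norm, the two covariances differ by at most
\[
C\sum_a\omega_a^2\big(\sqrt n\;\E|\chi_aq_a-L\bar q_a|+L\big)\le Cn\sum_a\omega_a^2=o(1).
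\]
By (T3), we may replace $\mu X_2Jh$ by $\mu X_2\bar Jh$ plus independent $N(0,\Psi)$ noise.

(c) \textit{Replacing the pairs.} The responses are now linear in the pairs $(\psi_{1j},\varphi_{1j})$ and $(h_j,\varphi_{2j})$, and $\|\bar J\|\le4\lambda\Gamma\le1$. Replace each pair by base variables plus an independent $N(0,\nu_1\Lambda_\sigma)$ or $N(0,\nu_2\Lambda_\sigma)$ vector, according to its block.

(d) \textit{Comparison.} Given all base variables, $(Y_+,Y_-)$ is now normal with covariance at least $I/2$. Its mean and its diagonal covariance blocks do not depend on $\sigma$. Its off-diagonal block is $\sigma$ times
\[
\mu^2\nu_1X_1X_1'+\mu^2\nu_2X_2\bar JX_2'-\theta I .
\]
By \eqref{post} and \eqref{cancel},
\[
X_2\bar JX_2'=\lambda p_2\{F(Q)-F(Q-\tau H)\}=\lambda p_2(-\tau H+\mathcal E).
\]
So by \eqref{balance}, the matrix above equals
\[
\theta(I+H)+(\theta/\tau)(-\tau H+\mathcal E)-\theta I=(\theta/\tau)\,\mathcal E .
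\]
Its Frobenius norm is at most $n^{-1/2}$, since $\theta/\tau\le1$. By (T3), the two laws are within $o(1)$. This proves the bound for the third term of $\underline r_n$.

\step{Step 6. (The second term.)} Take $\Sigma=I$, omit the second block, and set
\[
p_1=p\wedge n^2,\qquad\theta=\min\Big\{\frac{s_-}{20nK^{12}},\ \frac{c\sqrt{p_1}}{n}\Big\},\qquad\nu_1=\frac{\theta}{\mu^2p_1}\le\frac{\rho_1}{K^{10}} .
\]
Draw the first block as in Step 3, and take $D=Y_-$ and $Y=Y_+$. Wp $\to1$, both coefficient vectors have at most $s_-$ nonzero entries and norm $o(1)$, and all columns of $X$ have norm at most $2\sqrt n$. After the replacements in Step 5(c), the off-diagonal block is $\sigma\theta H$. Since $\E\|H\|_F^2=n(n+1)/p_1$, (T3) bounds the total variation by $1/3+o(1)$ if $c$ is small. This completes part (ii).

\step{Step 7. (Part (iii).)} The bounds for the first two terms use $\Sigma=I$. For the third, we may assume $\eta\le1$. Keep $K_0$, and apply Lemma \ref{lem:rational} with a constant $w_0>0$ so small that $\Gamma\le CK^5n^{\eta/2}$. Then \eqref{cancel} still holds. Steps 2--5 use $\Gamma$ only through the product $\lambda\Gamma$, so they are unchanged, and $\theta$ falls by a factor of at most $Cn^{\eta/2}$.

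Since $p=O(n)$, we have $\|R\|=O(1)$. Also $I/2\preceq\Omega\preceq(2+4z_+/w_0)I$. By \eqref{rows}, the eigenvalues of $\Sigma$ lie in $[1/M,M]$ for a constant $M$. \qed

\section{Tools}

\subsection{Standard Inequalities}
For Bernstein's and Hoeffding's inequalities, nets, and concentration of measure, see \cite{Ver}. We also use the following facts.
\begin{itemize}
\item[(T1)] (Decoupling \cite{dlP}.) Let $\xi_i$ be independent, with independent copies $\tilde\xi_i$, and let $f_{ij}$ be measurable. There is an absolute constant $C$ such that for all $t>0$,
\[
\Pr\Big(\Big|\sum_{i\ne j}f_{ij}(\xi_i,\xi_j)\Big|\ge Ct\Big)\le C\,\Pr\Big(\Big|\sum_{i\ne j}f_{ij}(\xi_i,\tilde\xi_j)\Big|\ge t\Big).
\]
\item[(T2)] The singular values of a $q_1\times q_2$ standard normal matrix, $q_1\ge q_2$, lie within $\sqrt{q_2}+t$ of $\sqrt{q_1}$ with probability at least $1-2e^{-t^2/2}$. By Anderson's inequality, the upper bound persists for independent centered normal columns with covariances at most $I$.
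\item[(T3)] If $\Lambda_0,\Lambda_1\succeq I/2$, Pinsker's inequality gives
\[
\TV\big(N(u_0,\Lambda_0),N(u_1,\Lambda_1)\big)\le C\big(\|u_0-u_1\|+\|\Lambda_0-\Lambda_1\|_F\big).
\]
\item[(T4)] Let $P$ project onto a subspace of $\R^q$ that has a rotation-invariant law and dimension at most $r$. With probability at least $1-2/q$, every unit $\delta$ with $\|\delta\|_0\le j$ satisfies $\|P\delta\|^2\le C(r+j\log q)/q$. This follows from concentration on the sphere and a net.
\end{itemize}

\subsection{Sparse Laws with Prescribed Moments}
Let $\pi_\rho$ put mass $1-\rho$ at the origin of $\R^2$ and spread mass $\rho$ uniformly over $[-1,1]^2$.

\begin{lemma}\label{lem:match}
Let $K\ge8$, $\rho\in(0,1]$, $u\in\R^2$ and $\Lambda\succeq0$, with $\|u\|+\|\Lambda\|\le\rho K^{-9}$.

(i) There is a law $\pi_\rho[u,\Lambda]$ on $[-1,1]^2$, with mass $1-\rho$ at the origin, that has the same moments as $\pi_\rho*N(u,\Lambda)$ up to total degree $K$.

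(ii) Let $A_1,A_2$ have these two laws, and let $Z\sim N(0,I/2)$ be independent of them. If $E$ is a matrix with two columns and $\|E\|$ is below an absolute constant, then $\TV(EA_1+Z,\,EA_2+Z)\le2^{-K}$.
\end{lemma}

\begin{proof}
(i) For a polynomial $f$ of degree at most $K$, let $\ell(f)$ be its integral under $\pi_\rho*N(u,\Lambda)$ minus its integral under $\pi_\rho$. Then
\[
\ell(f)=\int(e^{\mathcal D}-1)f\,d\pi_\rho,\qquad\mathcal D=u'\nabla+\tfrac12\tr(\Lambda\nabla^2).
\]
Markov's inequality for polynomials states that $\|\partial_jf\|_\infty\le K^2\|f\|_\infty$ on $[-1,1]^2$. So $\|\mathcal Df\|_\infty\le2\rho K^{-5}\|f\|_\infty$, and $|\ell(f)|\le4\rho K^{-5}\|f\|_\infty$.

Let $f_1,f_2,\dots$ be the product Legendre polynomials of total degree at most $K$, orthonormal for the uniform law. There are at most $(K+1)^2$ of them, and each is bounded by $K+1$. Put $q=1+\rho^{-1}\sum_j\ell(f_j)f_j$. Then $|q-1|\le4K^{-5}(K+1)^4\le1$. Since $\ell(1)=0$, $q$ is a probability density with respect to the uniform law. Replace the uniform component of $\pi_\rho$ by this density.

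(ii) Rescale so that $Z\sim N(0,I)$, with density $f_0$. Let $f_1,f_2$ be the densities being compared, and let $\nu$ be the difference of the laws of $A_1$ and $A_2$. Both laws satisfy $\E\|A\|^j\le(C\sqrt j)^j$. Hence
\begin{align*}
4\TV^2\le\int\frac{(f_1-f_2)^2}{f_0}&=\iint e^{\langle Ea,Eb\rangle}\,d\nu(a)\,d\nu(b)\\
&=\sum_{j>K}\frac1{j!}\Big\|\int(Ea)^{\otimes j}d\nu(a)\Big\|^2\le4\sum_{j>K}\big(eC^2\|E\|^2\big)^j .
\end{align*}
The claim follows once $eC^2\|E\|^2\le1/4$.
\end{proof}

\subsection{Approximation by Resolvents}

\begin{lemma}\label{lem:rational}
Let $0<z_-<z_+$, $0\le w_0\le1/2$ and $K\ge3$. There is $C\ge1$, depending only on $z_\pm$, and there are numbers $\gamma_\kappa$ and $t_\kappa\ge0$, $\kappa\le K$, such that
\[
\sum_\kappa|\gamma_\kappa|\le\Gamma:=CK^5e^{3K\sqrt{w_0}},
\]
and $F(z)=\sum_\kappa\gamma_\kappa/(z+t_\kappa)$ satisfies
\[
|F(z)-(z_+-z)|\le C\Gamma\,(1-z_-/z_+)^K\qquad\text{on }[z_-,z_+].
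\]
If $w_0>0$, then $t_\kappa\le z_+/w_0$.
\end{lemma}

\begin{proof}
Let $w_1,\dots,w_K$ be the Chebyshev nodes of $[w_0,1]$, with Lagrange polynomials $l_\kappa$, and put $\tilde\gamma_\kappa=l_\kappa''(0)/2$. Then
\[
\sum_\kappa\tilde\gamma_\kappa w_\kappa^{i+1}=1\{i=1\}\qquad(0\le i\le K-2).
\]
We use three classical facts \cite{Rivlin}. The Lebesgue constant of these nodes is $O(\log K)$. A polynomial of degree below $K$ that is bounded by one on $[w_0,1]$ is bounded on $[0,1]$ by $\{(1+\sqrt{w_0})/(1-\sqrt{w_0})\}^K\le e^{3K\sqrt{w_0}}$. Such a polynomial $f$ satisfies $|f''(0)|\le4K^4\sup_{[0,1]}|f|$. Applied to $\sum_\kappa\mathrm{sign}(\tilde\gamma_\kappa)\,l_\kappa$, they give $\sum_\kappa|\tilde\gamma_\kappa|\le CK^5e^{3K\sqrt{w_0}}$.

Set $t_\kappa=z_+(1/w_\kappa-1)$ and $\gamma_\kappa=z_+^2\tilde\gamma_\kappa$. With $\xi=1-z/z_+\in[0,1-z_-/z_+]$,
\[
F(z)=z_+\sum_\kappa\frac{\tilde\gamma_\kappa w_\kappa}{1-w_\kappa\xi}=z_+\xi+z_+\sum_{i\ge K-1}\xi^i\sum_\kappa\tilde\gamma_\kappa w_\kappa^{i+1}.
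\]
Since $z_+\xi=z_+-z$, summing the geometric tail proves the claim.
\end{proof}

\end{document}
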